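\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}^3}
\newcommand{\na}{\nabla}
\newcommand{\ga}{\gamma}
\newcommand{\sr}{\sqrt{\rho}\,}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\fin}{\hfill$\Box$\medskip}

\title{On the blow-up of scale-invariant norms for the three-dimensional
barotropic compressible Navier--Stokes equations with vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
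We prove a compressible counterpart of the Escauriaza--Seregin--\v Sver\'ak
theorem. If a finite-energy strong solution in $\R$ with pressure $\rho^\ga$,
possibly containing vacuum, breaks down in finite time, then the scale-invariant
norm of $(\rho-\rho_\infty,u)$ in
$L^{3(\ga+1)/2}\times L^{3(\ga+1)/(\ga-1)}$ is unbounded, with an explicit
triple logarithmic rate. This holds for every $\ga>1$ and all physical
viscosities. For a range of parameters which includes Stokes' relation
$2\mu+3\lambda=0$ with $9/8\le\ga<3$, the norm of the density alone is unbounded.
This is a scale-invariant form of Nash's conjecture for barotropic flows. We also
show that a singularity with bounded weak Lebesgue norms leaves a density
concentration of critical strength at the blow-up time.
\end{abstract}

\section{Introduction and main results}

The motion of a viscous barotropic gas in $\R$ is governed by
\begin{equation}\label{ns}
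\begin{cases}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\na P=Lu\triangleq\mu\Delta u+(\mu+\lambda)\na\dv u .
\end{cases}
\end{equation}
Here $\rho\ge0$ is the density, $u$ is the velocity, and $P=\rho^\ga$ with
$\ga>1$ is the pressure. The viscosities are constants with
\begin{equation}\label{phys}
\mu>0,\qquad 2\mu+3\lambda\ge0 .
\end{equation}
Given a constant $\rho_\infty\ge0$, we study the Cauchy problem
\begin{equation}\label{ic}
(\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0),\qquad
(\rho,u)\to(\rho_\infty,0)\quad\mbox{as }|x|\to\infty .
\end{equation}

Local strong solutions with vacuum were constructed by Cho--Choe--Kim \cite{CCK}
under a compatibility condition on the data, which was removed by Huang \cite{Hu}
and by Gong--Li--Liu--Zhang \cite{GLLZ}. These solutions need not be global:
Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} and
Buckmaster--Cao-Labora--G\'omez-Serrano \cite{BCG} found smooth flows which
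implode in finite time. The basic question left by the local theory is therefore
what must happen when a strong solution ceases to exist.

Nash \cite{Na} suggested that a flow should stay regular in the absence of gross
singularities, such as an infinite density. Huang--Li--Xin \cite{HLX} proved that
a strong solution can be continued as long as $\rho$ is bounded and $\sr u$
satisfies Serrin's condition. When $\lambda<7\mu$, the bound on the density
suffices; see \cite{HLX} and Sun--Wang--Zhang \cite{SWZ}. Wen--Zhu \cite{WZ}
extended the range to $\lambda<29\mu/3$ and replaced the $L^\infty$-norm of the
density by an $L^r$-norm with $r$ sufficiently large. The natural endpoint of such
criteria is determined by scaling. System \eqref{ns} is invariant under
\begin{equation}\label{scal}
(\rho^s,u^s)(x,t)\triangleq
\big(s^{-\frac1\ga}\rho,\ s^{-\frac{\ga-1}{2\ga}}u\big)
\big(s^{-\frac{\ga+1}{2\ga}}x,\ s^{-1}t\big),\qquad s>0,
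\end{equation}
which preserves the norms of $\rho$ in $L^{q_*}$ and of $u$ in $L^{r_*}$, where
\[
q_*\triangleq\frac{3(\ga+1)}2,\qquad r_*\triangleq\frac{3(\ga+1)}{\ga-1}.
\]
For incompressible flows the corresponding norm is that of $u$ in $L^3$.
Escauriaza--Seregin--\v Sver\'ak \cite{ESS} proved that it is unbounded at a
singularity, and Tao \cite{Ta} obtained a rate. To our knowledge no such endpoint
theorem has been available for \eqref{ns}. The purpose of this paper is to prove
one.

We write $\int f=\int_{\R}f\,dx$, denote by $\|\cdot\|_r$ and $\|\cdot\|_{r,b}$ the
norms of $L^r$ and of the Lorentz space $L^{r,b}$, and put
$D^1=\{f:\na f\in L^2\}$ and $D_0^1=D^1\cap L^6$. Moreover,
\[
\dot f=f_t+u\cdot\na f,\quad \nu=2\mu+\lambda,\quad P_\infty=\rho_\infty^\ga,\quad
G(\rho)=\rho\int_{\rho_\infty}^\rho\frac{\tau^\ga-P_\infty}{\tau^2}\,d\tau .
\]
Our initial data are those of \cite{Hu} which have finite energy: for some
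$q\in(3,6)$,
\begin{equation}\label{data}
\begin{gathered}
\rho_0\ge0,\quad \rho_0-\rho_\infty\in L^{\tilde p}\cap D^1\cap W^{1,q},\quad
u_0\in D^1_0,\\
E_0\triangleq\int\Big(\frac12\rho_0|u_0|^2+G(\rho_0)\Big)<\infty ,
\end{gathered}
\end{equation}
where $\tilde p=3/2$ if $\rho_\infty=0$, and $\tilde p=2$ otherwise.

\begin{definition}
For data satisfying \eqref{data}, the maximal strong solution $(\rho,u)$ is the
unique solution given by \cite[Theorem 1.1]{Hu}, continued in the same class to
the largest possible interval $[0,T^*)$; see Lemma \ref{loc}.
\end{definition}

The first theorem requires nothing of the viscosities beyond \eqref{phys}.

\begin{theorem}\label{t1}
Let $\ga>1$. There is $c=c(\ga,\mu,\lambda)>0$ such that every maximal strong
solution with $T^*<\infty$ satisfies
\begin{equation}\label{main1}
\limsup_{t\to T^*}\
\frac{\|\rho(t)-\rho_\infty\|_{q_*}+\|u(t)\|_{r_*,\infty}}
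{\big(\log\log\log\frac1{T^*-t}\big)^{c}}=\infty .
\end{equation}
\end{theorem}

The second theorem removes the velocity from the criterion.

\begin{theorem}\label{t2}
Assume that
\begin{equation}\label{visc}
1<\ga<3,\qquad
(3\ga+1)^2(\mu+\lambda)^2<4(\ga^2-1)(2\mu+\lambda)(3\mu+2\lambda).
\end{equation}
There is $c=c(\ga,\mu,\lambda)>0$ such that every maximal strong solution with
$T^*<\infty$ satisfies
\begin{equation}\label{main2}
\limsup_{t\to T^*}\
\frac{\|\rho(t)-\rho_\infty\|_{q_*}}
{\big(\log\log\log\frac1{T^*-t}\big)^{c}}=\infty .
\end{equation}
\end{theorem}

A density profile invariant under \eqref{scal} is homogeneous of degree
$-2/(\ga+1)$, and $|x|^{-2/(\ga+1)}$ lies in $L^{q_*,\infty}$ but not in $L^{q_*}$.
The last theorem shows that every singularity with bounded weak norms leaves a
concentration of this strength.

\begin{theorem}\label{t3}
Let $T^*<\infty$, and let $\|\rho(t)-\rho_\infty\|_{q_*,\infty}$ be bounded on
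$[T^*/2,T^*)$. Assume either that $\|u(t)\|_{r_*,\infty}$ is bounded on this
interval or that \eqref{visc} holds. Then
\begin{equation}\label{main3}
\limsup_{k\to\infty}\ \liminf_{t\to T^*}\ k^{q_*}\big|\{x:\rho(x,t)>k\}\big|>0 .
\end{equation}
In particular, $\lim_{t\to T^*}\|\rho(t)-\rho_\infty\|_{q_*}=\infty$.
\end{theorem}

We add some comments on these statements.

\begin{remark}\rm
Under Stokes' relation $2\mu+3\lambda=0$, the second inequality in \eqref{visc}
reads $71\ga^2-6\ga-81>0$, which is true for $\ga\ge9/8$. For $\ga=5/3$ it holds
whenever $\lambda\le0.24\mu$. Thus a monatomic gas obeying Stokes' relation cannot
break down while $\rho-\rho_\infty$ is bounded in $L^4$. For a diatomic gas
($\ga=7/5$) the space is $L^{18/5}$.
\end{remark}

\begin{remark}\rm
No smallness, and no upper or positive lower bound on the density, is assumed.
When $\rho_\infty=0$, Theorem \ref{t1} implies that the velocity and the sound
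speed cannot both remain bounded in $L^{r_*}$. As $\ga\to\infty$ we have
$r_*\to3$, the exponent of \cite{ESS}, and the rate in \eqref{main1} has the same
form as in \cite{Ta}. For incompressible results in the spirit of Theorem
\ref{t3}, see Barker--Prange \cite{BP}.
\end{remark}

\begin{remark}\rm
Condition \eqref{visc} is more restrictive than the conditions on the viscosities
in \cite{HLX,SWZ,WZ}, and we do not know whether Theorem \ref{t2} holds without it.
Bounded domains are not treated here.
\end{remark}

Let us describe the argument. The proofs in \cite{ESS,Ta} rest on Carleman
estimates for the heat operator, which are not available for $\rho\partial_t-L$
when $\rho$ may vanish or be unbounded. We replace them by the transport of mass.
Under scale-invariant bounds, most of the gas at pressure $s$ needs a time at least
of order $1/s$ to expand. Hence, if a range of pressure levels is almost unoccupied
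at a time $T$, it was almost unoccupied shortly before $T$ (Lemma \ref{back}). A
bound in $L^{q_*}$ produces such a gap by the pigeonhole principle.

The main step is to show that no concentration can survive above a gap
(Proposition \ref{pro}). The energy is too weak for this, while Hoff's estimate for
$\sr\dot u$ does not close, because concentrations at very small scales may have
critical norms of order one. We truncate the pressure at a level
$K(t)=N/(T-t)$, and replace the acceleration by a Yosida approximation associated
with the operator $\rho^{-1}L$ at the same time scale. The resulting functional
satisfies an exact identity, in which the pressure above $K$ is damped at a rate
comparable to $K$ and the velocity enters the convective terms only through
$\rho u$. This leads to a differential inequality which is linear in the
functional, and the gap makes its coefficients small.

Several ingredients are borrowed. The effective viscous flux and the estimate for
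$\dot u$ are due to Hoff \cite{Ho}. The transport identity for the logarithm of the
density comes from Lions \cite{Li} and Desjardins \cite{De}. The subtraction of
$\nu^{-1}\na\Delta^{-1}P$ from the velocity is taken from \cite{SWZ}; a version
with truncated pressure is used by Hong--Peng--Zhu \cite{HPZ} to prove uniqueness.
The multiplier $|u|^{p-2}u$ appears in \cite{Ho,HLX,SWZ,WZ}, and counting occupied
scales at the final time is an idea from \cite{Ta}.

Section 2 recalls known facts. Section 3 contains the key estimate. In Section 4 we
control the velocity by the density and derive the higher order bounds needed for
continuation. The theorems are proved in Section 5.

\section{Preliminaries}

We start with the local theory.

\begin{lemma}[{\cite[Theorem 1.1 and Proposition 3.1]{Hu}}]\label{loc}
Under \eqref{data}, problem \eqref{ns}--\eqref{ic} has a unique strong solution on
an interval $[0,T_0]$, with
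$\rho-\rho_\infty\in C([0,T_0];L^{\tilde p}\cap D^1\cap W^{1,q})$ and
\[
\begin{gathered}
\na u,\ \sqrt t\,\na^2u,\ \sqrt{t\rho}\,u_t,\ t\na u_t\in L^\infty(0,T_0;L^2),\\
t\na u\in L^\infty(0,T_0;W^{1,q}),\qquad
\sr u_t,\ \sqrt t\,\na u_t\in L^2(0,T_0;L^2).
\end{gathered}
\]
The time $T_0>0$ depends only on the parameters and on an upper bound for
$\|\na u_0\|_2+\|\rho_0-\rho_\infty\|_{L^{\tilde p}\cap D^1\cap W^{1,q}}$.
\end{lemma}

The next two standard estimates are needed only in Lemma \ref{cont}.

\begin{lemma}[\cite{Ho,HLX}]\label{hoff}
For positive times, a strong solution satisfies
\[
\frac d{dt}\|\sr\dot u\|_2^2+\mu\|\na\dot u\|_2^2
\le C(\ga,\mu,\lambda)\big(\|\na u\|_4^4+\|P\na u\|_2^2\big).
\]
\end{lemma}

\begin{lemma}[\cite{HLX}]\label{bkm}
If $3<q<\infty$, $\na u\in L^2$ and $\na^2u\in L^q$, then
\[
\|\na u\|_\infty\le C(q)\big[(\|\dv u\|_\infty+\|\curl u\|_\infty)
\log(3+\|\na^2u\|_q)+\|\na u\|_2+1\big].
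\]
\end{lemma}

The operators $\na^2\Delta^{-1}$ and $\na^2L^{-1}$ are bounded on $L^r$ and on
$L^{r,\infty}$ for $1<r<\infty$. The kernel of $\na L^{-1}$ is $O(|x|^{-2})$, so
O'Neil's inequalities \cite{ON} give
\begin{equation}\label{oneil}
\|fg\|_{r,b}\le C\|f\|_{r_1,\infty}\|g\|_{r_2,b},\qquad
\|\na L^{-1}f\|_{3r/(3-r),\,b}\le C\|f\|_{r,b}.
\end{equation}
Here $1\le b\le\infty$, with $1/r=1/r_1+1/r_2<1$ in the first inequality and
$1<r<3$ in the second. The bilinear form of $-L$ on $D_0^1$ is
\[
Q(f,g)=\int(\nu\dv f\dv g+\mu\curl f\cdot\curl g),
\]
and $Q(f)\triangleq Q(f,f)$ is comparable to $\|\na f\|_2^2$.

Three more exponents will be used:
\[
n=\frac{q_*}\ga\in\Big(\frac32,3\Big),\qquad
p_*=\frac{3\ga+1}{\ga-1}>3,\qquad m=\frac{n+3}2\in(2,3).
\]
They satisfy $n<m$ and
\begin{equation}\label{exps}
\frac1{2q_*}+\frac1{2n}=\frac1{q_*}+\frac1{r_*}=\frac13,\qquad
p_*=r_*\Big(1-\frac1{q_*}\Big),\qquad m=\frac{3p_*}{p_*+1}.
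\end{equation}
The scaling \eqref{scal} divides $P$, $\rho|u|^2$ and $\na u$ by $s$, multiplies
volumes by $s^n$, and preserves $\int\rho|u|^{p_*}$.

From now on $(\rho,u)$ is a maximal strong solution with $T^*<\infty$, and
$t_0\in(0,T^*)$ is fixed. Positive constants $C,c$ depend only on
$\ga,\mu,\lambda$, while $C_0$ may also depend on $\rho_\infty$, $E_0$, $T^*-t_0$
and $\|u(t_0)\|_\infty$. Put
\[
k_0=2\rho_\infty+1,\qquad s_0=k_0^\ga,\qquad \rho^\sharp=\rho\one_{\{\rho>k_0\}} .
\]
Since $|P-P_\infty|^2\le C_0G$ for $\rho\le k_0$ and $P\le CG$ for $\rho>k_0$, the
energy identity gives
\begin{equation}\label{en}
\sup_{t<T^*}\Big(\int(\rho|u|^2+G)+\int_{\{\rho\le k_0\}}|P-P_\infty|^2
+\int_{\{\rho>k_0\}}P\Big)+\int_0^{T^*}\|\na u\|_2^2\,dt\le C_0 .
\end{equation}

For a function $g(\rho,t)$ set $\HH[g]=\rho\int_0^\rho g(\tau,t)\tau^{-2}d\tau$. For
the functions $g$ used below, the continuity equation yields
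\begin{equation}\label{ren}
\frac d{dt}\int\HH[g]=-\int g\dv u+\int\HH[\partial_tg],
\end{equation}
where $\partial_t g$ is taken at fixed $\rho$. If $s_0\le K\le\infty$, $r\ge2$ and
$\pi=\min\{P,K\}-P_\infty$, then
\begin{equation}\label{hb}
c(r)\min\{P,K\}^r\one_{\{\rho>k_0\}}\le\HH[\pi_+^r]\le K^{r-1}G .
\end{equation}
The lower bound follows by restricting the integral to $3\rho/4<\tau<\rho$.

\section{A priori estimates (I)}

Fix $T$ with $(t_0+T^*)/2\le T<T^*$. In this section and the next, $M$ is a number
larger than a suitable constant $C_0$, and
\[
X\lesssim Y\quad\mbox{means}\quad X\le M^CY .
\]
Throughout this section we assume the following scale-invariant bounds on $[t_0,T]$:
\begin{align}
&k^{q_*}|\{\rho(t)>k\}|\le M &&\mbox{for }k\ge k_0,\label{H1}\\
&\xi^{p_*}\int_{\{|u(t)|>\xi\}}\rho\le M &&\mbox{for }\xi>0,\label{H2}\\
&\int_I\|u^s\|_{L^3+L^\infty}\,dt\le M(1+|I|)
&&\mbox{for }s\ge s_0\mbox{ and intervals }I\subset[st_0,sT].\label{H3}
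\end{align}
The occupation of the pressure level $s$ is measured by
\[
a(t,s)\triangleq s^n|\{P(t)>s\}| .
\]
By \eqref{H1}, $a(t,s)\le M$ for $s\ge s_0$. Our goal is to show that a gap in the
occupied levels implies a subcritical bound.

\begin{proposition}\label{pro}
There are constants $C_1,C_2>1$, depending only on $\ga,\mu,\lambda$, with the
following property. If $S\ge\exp(M^{C_1})$ and
\begin{equation}\label{gap}
a(T,s)\le\exp(-M^{C_1})\qquad\mbox{for }S^{1/2}\le s\le S^{C_2},
\end{equation}
then $\int\rho^\sharp(T)^{\ga m}\le S^{C_2}$.
\end{proposition}

The proof requires four lemmas. The first concerns $e\triangleq\rho|u|^2+P$.

\begin{lemma}\label{elem}
For $t\in[t_0,T]$, $s>0$ and $0<\theta\le1/2$,
\begin{equation}\label{e1}
s^n|\{e(t)>s\}|\lesssim\theta^{-n}a(t,\theta s)+\theta^{(p_*-2)/(2\ga)} .
\end{equation}
Moreover,
\begin{equation}\label{e2}
\sup_{s\ge2s_0}s^n|\{e>s\}|+\|\rho|u|^2\|_{n,\infty}+\|\rho u\|_{3,\infty}\lesssim1 .
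\end{equation}
\end{lemma}

\pf On the set $\{e>s,\ P\le\theta s\}$ we have $\rho|u|^2>s/2$, and hence
$|u|>\xi$, where $2\xi^2=\theta^{-1/\ga}s^{1-1/\ga}$. By \eqref{H2}, the measure of
this set is at most
\[
\frac2s\int_{\{|u|>\xi\}}\rho|u|^2\lesssim s^{-1}\xi^{2-p_*}
=C\theta^{(p_*-2)/(2\ga)}s^{-n}.
\]
This proves \eqref{e1}. Taking $\theta=1/2$ bounds the first term in \eqref{e2}.
The second is then bounded by using \eqref{en} for the levels below $2s_0$. Finally,
\[
\rho|u|\le(\rho^\sharp)^{1/2}\sr|u|+k_0^{1/2}\sr|u| .
\]
The first summand is bounded in $L^{3,\infty}$ by \eqref{oneil} and \eqref{exps},
and the second is bounded in $L^2\cap L^{2n,\infty}\subset L^3$. \fin

The next lemma takes the place of backward uniqueness.

\begin{lemma}\label{back}
For $t_0\le t<t'\le T$, $s\ge s_0$ and $B\ge1$,
\begin{equation}\label{b1}
a(t,s)\lesssim\frac{1+s(t'-t)}B+\Big(2^{nB}a\big(t',2^{-B}s\big)\Big)^{1/2}.
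\end{equation}
\end{lemma}

\pf We work with $(\rho^s,u^s)$ on $I=[st,st']$ and drop the superscript. Then
\eqref{H1} holds for all $k\ge1$, while \eqref{H2} and the two norms in \eqref{e2}
are unchanged.

Let $\sigma$ solve $\sigma_t+\dv(\sigma u)=0$ on $I$, with initial value
$\rho\one_{\{\rho>1\}}$. Then $0\le\sigma\le\rho$, and the mass of $\sigma$ is
constant and satisfies $a(t,s)\le\int\sigma\lesssim1$. Since $q_*>3$,
\[
\int\sigma^3\le\int\sigma+\int_{\{\rho>1\}}\rho^3\lesssim1 .
\]
Thus $\int\sigma|f|\lesssim\|f\|_{L^{3/2}+L^\infty}$ for all $f$. Using
$\sigma|u|\le\sigma+\rho|u|\one_{\{|u|>1\}}$ and
$\sigma^2|u|^2\le\sigma\rho|u|^2$, we also obtain
$\|\sigma u\|_{L^1\cap L^2}\lesssim1$.

Choose a Schwartz function $\chi$ with $\hat\chi=1$ near the origin, and set
\[
\Pi f=f-\chi*f,\qquad \varphi=\Pi\Delta^{-1}\dv(\rho u).
\]
Apply $\Pi\Delta^{-1}\dv$ to the momentum equation and use the continuity
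equation. Where $\rho>0$, this gives
\[
(\partial_t+u\cdot\na)(\nu\log\rho+\varphi)=h\triangleq
u\cdot\na\varphi-\Pi P-\Pi\Delta^{-1}\dv\dv(\rho u\otimes u)-\nu\chi*\dv u .
\]
The kernel of $\Pi\Delta^{-1}\dv$ is integrable. Hence \eqref{e2} bounds both
$\varphi$ and $\na\varphi$ in $L^{3,\infty}\subset L^2+L^\infty$, and therefore
\[
\int\sigma|\varphi|+\int\sigma|u||\na\varphi|\lesssim1 .
\]
Since $n>3/2$, the second and third terms of $h$ are bounded in
$L^{3/2}+L^\infty$. The last term satisfies
$\|\chi*\dv u\|_\infty\le C\|u\|_{L^3+L^\infty}$. By \eqref{H3}, it follows that
$\int_I\int\sigma|h|\,dt\lesssim1+|I|$.

Let $X$ be the flow map of the Lipschitz field $u$ from time $st$ to time $st'$.
Integrating along trajectories, we find
\[
\int\sigma(x,st)\,\big|\log P(X(x),st')-\log P(x,st)\big|\,dx\lesssim1+|I| .
\]
Consequently, apart from a mass $\lesssim(1+|I|)/B$, all of $\sigma$ arrives in the
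set $\{P(st')>2^{-B}\}$. This set has measure $2^{nB}a(t',2^{-B}s)$. As
$\|\sigma\|_2\lesssim1$, the Cauchy--Schwarz inequality gives \eqref{b1}. \fin

We now introduce the main functional. With a large constant $N$ to be chosen, let
\[
K(t)=\frac N{T-t},\qquad \Lambda=NK,\qquad\mbox{so that}\quad
\frac{K'}K=\frac{\Lambda'}\Lambda=\frac KN .
\]
We consider only times $t\in[t_0,T)$ with $K\ge s_0$; in particular
$K\ge2P_\infty$. Split $P-P_\infty=\pi+P_d$, where
\[
\pi=\min\{P,K\}-P_\infty,\qquad P_d=(P-K)_+,
\]
and put $U=\nu^{-1}\na\Delta^{-1}\pi$. Then $LU=\na\pi$.

Let $V=\{f\in D^1_0:\sr f\in L^2\}$. This space is $D_0^1$ if $\rho_\infty=0$ and
$H^1$ if $\rho_\infty>0$. By the Lax--Milgram lemma there are unique $w,\zeta\in V$
with
\[
(\Lambda\rho-L)w=-L(u-U),\qquad(\Lambda\rho-L)\zeta=-Lw .
\]
Setting $z=u-U-w$ and $y=w-\zeta$, we have
\begin{equation}\label{zy}
u=U+z+w,\qquad -Lz=\Lambda\rho w,\qquad -Ly=\Lambda\rho\zeta .
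\end{equation}
Testing the last equation with $y$ and with $w$ shows that
\[
Q(y)+\Lambda\|\sr\zeta\|_2^2=\Lambda\int\rho\zeta\cdot w=Q(y,w).
\]
Hence
\begin{equation}\label{res}
Q(y)\le Q(w),\qquad\|\sr\zeta\|_2\le\|\sr w\|_2,\qquad
\Lambda\int\rho\zeta\cdot w\le Q(w).
\end{equation}
Testing the equation for $z$ with $u$ and with $w$ gives
$Q(z)+\Lambda\|\sr w\|_2^2=\Lambda\int\rho w\cdot u-Q(z,U)$. Thus, by \eqref{en},
\begin{equation}\label{low}
\|\na z\|_2^2+\Lambda\|\sr w\|_2^2\le C_0\Lambda\|\sr w\|_2+C\|\pi\|_2^2 .
\end{equation}
Finally, define
\begin{gather*}
\FF=\int\Big(\frac12\rho|w|^2+\HH[P_d]\Big),\qquad Z=\int\HH[\pi_+^m],\\
W^2=\|\na w\|_2^2+K\|\sr w\|_2^2,\qquad
J=\int\big(e+K^{-1}|\na U|^2\big)\big(|\na z|^2+|\na y|^2\big).
\end{gather*}

\begin{lemma}\label{ener}
There are $\delta,N>0$, depending only on $\ga,\mu,\lambda$, such that
$\Phi\triangleq K^{m-1}\FF+\delta Z$ satisfies
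\begin{equation}\label{phi}
\Phi'+cK^{m-1}W^2\le CK^{m-2}J+C_0K^{m-3}\big(1+\|\na u\|_2^2\big).
\end{equation}
\end{lemma}

\pf On compact time intervals, Lemma \ref{loc} bounds $\na u_t$, $\pi_t$ and
$\rho_t$ in $L^2$, and also $\rho_t$ in $L^{3/2}$ when $\rho_\infty=0$. Hence the
isomorphism $\Lambda\rho-L:V\to V'$ and the right-hand side $L(u-U)\in V'$ are
locally Lipschitz in time, and so is $w\in V$. This justifies the following
computations. Until $N$ is fixed, all constants are independent of $N$.

By \eqref{zy}, the momentum equation reads
$\rho\dot u=Lw-\Lambda\rho w-\na P_d$. We test it with $\zeta$. Since
$Q(\zeta,w)+\Lambda\int\rho\zeta\cdot w=Q(w)$, we obtain
\begin{equation}\label{i1}
\int\rho\dot u\cdot\zeta=-Q(w)+\int P_d\dv\zeta .
\end{equation}
Write $\dot u=\dot w+u\cdot\na z+(z_t+\dot U)$. The last bracket equals
$u_t-w_t+u\cdot\na U$ and so belongs to $V$. The equation for $y$ therefore gives
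\begin{equation}\label{i2}
\int\rho\zeta\cdot(z_t+\dot U)=\Lambda^{-1}Q(y,z_t)+\Lambda^{-1}Q(y,\dot U).
\end{equation}
Next, differentiate $-Lz=\Lambda\rho w$ in time and test with $y$. By the
continuity equation,
\begin{equation}\label{i3}
\Lambda^{-1}Q(y,z_t)=\int\rho\dot w\cdot y+\int\rho w\cdot(u\cdot\na y)
+\frac KN\int\rho w\cdot y .
\end{equation}
Since $K$ increases, and $\dv U=(K-P_\infty)/\nu\ge K/(2\nu)$ where $P_d>0$,
formula \eqref{ren} implies
\begin{equation}\label{i4}
\frac d{dt}\int\HH[P_d]\le-\frac K{2\nu}\|P_d\|_1-\int P_d\dv(z+w).
\end{equation}
Combining \eqref{i1}--\eqref{i4} and recalling that $\zeta+y=w$, we arrive at
\begin{equation}\label{id}
\begin{aligned}
&\FF'+Q(w)+\frac K{2\nu}\|P_d\|_1+\frac KN\int\rho w\cdot y\\
&\quad\le-\int P_d\dv(z+y)
-\int\rho\big(\zeta\cdot(u\cdot\na z)+w\cdot(u\cdot\na y)\big)
-\Lambda^{-1}Q(y,\dot U)\\
&\quad\triangleq I_1+I_2+I_3 .
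\end{aligned}
\end{equation}

By \eqref{res}, the last term on the left satisfies
\[
\frac KN\int\rho w\cdot y\ge\frac KN\|\sr w\|_2^2-N^{-2}Q(w).
\]
Since $P_d\le e$ and $\rho|u|^2\le e$, we also have
\[
|I_1|\le C\|P_d\|_1^{1/2}J^{1/2},\qquad|I_2|\le2\|\sr w\|_2J^{1/2}.
\]
To estimate $I_3$, we use $\nu\dv U=\pi$, $\curl U=0$ and
\[
|\dot\pi|\le\ga(|\pi|+P_\infty)|\dv u|+K'\one_{\{P\ge K\}},\qquad
K'\one_{\{P\ge K\}}\le4\pi^2 .
\]
Commuting $\dv$ and $\curl$ with the material derivative, we find
\[
|\dv\dot U|+|\curl\dot U|\le C|\na U|\big(|\na U|+|\na z|+|\na w|\big)+C_0|\na u| .
\]
As $\|\na y\|_2\le C\|\na w\|_2$, it follows that
\[
|I_3|\le C\Lambda^{-1}\|\na w\|_2\big(\|\pi\|_4^2+K^{1/2}J^{1/2}+C_0\|\na u\|_2\big).
\]
For $N\ge2$, these estimates turn \eqref{id} into
\begin{equation}\label{F1}
\begin{aligned}
&\FF'+c\big(\|\na w\|_2^2+K\|P_d\|_1\big)+\frac KN\|\sr w\|_2^2\\
&\qquad\le2\|\sr w\|_2J^{1/2}+CK^{-1}J+C\Lambda^{-2}\|\pi\|_4^4
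+C_0K^{-2}\|\na u\|_2^2 .
\end{aligned}
\end{equation}

We turn to $Z$. With $k=K^{1/\ga}$,
\[
\HH[\partial_t\pi_+^m]\le mK^{m-1}K'(\rho/k-1)_+\le3K^mP_d .
\]
Insert $\dv u=\pi/\nu+\dv z+\dv w$ in \eqref{ren}. Young's inequality and the bound
$\pi_+^{m-1}\le K^{m-2}\min\{K,e\}$ give
\begin{equation}\label{Z1}
Z'+\frac1{2\nu}\int\pi_+^{m+1}
\le CK^{m-1}\big(\|\na w\|_2^2+K\|P_d\|_1+K^{-1}J\big).
\end{equation}
Furthermore, \eqref{en} and $\pi\le K$ imply
\begin{equation}\label{Z2}
K^{m-1}\Lambda^{-2}\|\pi\|_4^4\le N^{-2}\int\pi_+^{m+1}+C_0K^{m-3}.
\end{equation}
Since $P_d/P$ is nondecreasing in $\rho$, we have $(\ga-1)\HH[P_d]\le P_d$, and so
\begin{equation}\label{Z3}
(K^{m-1})'\FF\le K^{m-1}\frac KN
\Big(\frac{m-1}2\|\sr w\|_2^2+\frac2{\ga-1}\|P_d\|_1\Big).
\end{equation}

Multiply \eqref{F1} by $K^{m-1}$ and add $\delta$ times \eqref{Z1}. First choose
$\delta$ so small that the first two terms on the right of \eqref{Z1} are absorbed.
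Then choose $N$ so large that the first term on the right of \eqref{Z2} and the last
term of \eqref{Z3} are absorbed. Because $(m-1)/2<1$, a positive multiple of
$K^m\|\sr w\|_2^2$ remains on the left. Young's inequality applied to
$\|\sr w\|_2J^{1/2}$ now yields \eqref{phi}. \fin

From now on $\delta$ and $N$ are fixed. The following lemma shows that a gap makes
$J$ small.

\begin{lemma}\label{small}
Let $0<\eta<1$ and $2s_0\le S\le\eta K$. Suppose that, at the time under
consideration,
\begin{equation}\label{S}
s^n|\{e>s\}|\le\eta\qquad\mbox{for }S\le s\le K/\eta .
\end{equation}
Then
\begin{equation}\label{J}
K^{-1}J\lesssim\eta^cW^2+SK^{-1}\|\na z\|_2^2 .
\end{equation}
\end{lemma}

\pf Using \eqref{en} for $P\le s_0$, and \eqref{H1} and \eqref{S} for the higher
levels, we first note that
\begin{equation}\label{pin}
\|\pi\|_{2n}^{2n}\lesssim S^n+\eta K^n\lesssim\eta K^n,\qquad
\|\pi\|_3^3\lesssim K^{3-n}.
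\end{equation}
Apply the scaling \eqref{scal} with $s=K$, transforming $U,z,w,y,\zeta$ like $u$.
All terms of \eqref{J} are multiplied by the same factor. The numbers $K$,
$\Lambda$, $S$, $k_0$ become $1$, $N$, $S'=S/K$, $k_0'=k_0K^{-1/\ga}$, and
\[
(k_0')^\ga\le S'\le\eta .
\]
By \eqref{pin}, we now have $\|\na U\|_{2n}\lesssim\eta^{1/(2n)}$ and
$\|\na U\|_3\lesssim1$.

Let $(f,\omega)$ be either $(z,w)$ or $(y,\zeta)$. Then $-Lf=N\rho\omega$, and
$\|\sr\omega\|_2+\|\omega\|_6\le CW$ by \eqref{res}. Since $q_*>3$,
\begin{equation}\label{f6}
\|\na f\|_6\le C\|\rho\omega\|_2
\le C\|\sr\omega\|_2+C\|\rho\one_{\{\rho>1\}}\|_3\|\omega\|_6\lesssim W .
\end{equation}
Splitting $\rho\omega$ over $\{\rho\le k_0'\}$ and $\{\rho>k_0'\}$, and using
\eqref{oneil} and \eqref{H1}, we may also write
\[
\na f=F_1+F_2,\qquad\|F_1\|_6\le C(k_0')^{1/2}W,\qquad\|F_2\|_{j,2}\lesssim W,
\]
where $\frac1j=\frac1{2q_*}+\frac12-\frac13=\frac12-\frac1{2n}$. Hence, for any
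function $g$,
\begin{equation}\label{gf}
\|g\na f\|_2\lesssim\big((k_0')^{1/2}\|g\|_3+\|g\|_{2n,\infty}\big)W .
\end{equation}

For $g=|\na U|$ the right-hand side of \eqref{gf} is $\lesssim\eta^cW$. For
$g=e^{1/2}\one_{\{S'<e\le1/\eta\}}$, assumption \eqref{S} gives
\[
\|g\|_{2n,\infty}\le C\eta^{1/(2n)},\qquad
\|g\|_3\le C\eta^{1/3}(S')^{\frac12-\frac n3}=C\eta^{1/3}(S')^{-\frac1{2\ga}},
\]
so the right-hand side of \eqref{gf} is again $\lesssim\eta^cW$. Next, \eqref{e2}
gives $\int_{\{e>1/\eta\}}e^{3/2}\lesssim\eta^{n-3/2}$, and so, by \eqref{f6},
\[
\int_{\{e>1/\eta\}}e|\na f|^2\lesssim\eta^cW^2 .
\]
Finally, $\int_{\{e\le S'\}}e|\na f|^2\le S'\|\na f\|_2^2$, which for $f=y$ is at
most $C\eta W^2$. Adding these bounds proves \eqref{J}. \fin

\noindent{\it Proof of Proposition \ref{pro}.} We first fix the parameters.
Choose $\eta=M^{-C}$ so small that, when \eqref{J} is inserted in \eqref{phi}, the
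term containing $\eta^cW^2$ is absorbed on the left. By \eqref{e1}, there are
$\theta$ and $\eta_1$, both of the form $M^{-C}$, such that \eqref{S} follows from
\begin{equation}\label{S2}
a(t,s)\le\eta_1\qquad\mbox{for }\theta S\le s\le K(t)/\eta .
\end{equation}
In this range $s(T-t)\le N/\eta$. By Lemma \ref{back}, we can choose $B=M^C$ and
then $C_1$ so that, for $s_0\le s\le K(t)/\eta$,
\begin{equation}\label{imp}
a(T,2^{-B}s)\le\exp(-M^{C_1})\quad\Longrightarrow\quad a(t,s)\le\eta_1 .
\end{equation}
Enlarging $C_1$, we may assume that $S^{1/2}\ge2^B/\theta$ and that $S$ exceeds each
of the finitely many powers of $M$ which occur below. Set
\[
\beta=3-m=m-n\in(0,1),\qquad K_1=S^{3/\beta},\qquad C_2=12/\beta^2,\qquad
t_1=T-N/K_1 .
\]
Then $t_1\ge t_0$, and $K(t)\ge K_1\ge S/\eta$ on $[t_1,T)$. At time $t_1$,
\eqref{en} gives $\|\pi\|_2^2\le C_0K_1$. It follows from \eqref{low}, \eqref{en}
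and \eqref{hb} that $\Phi(t_1)\lesssim K_1^2$.

We claim that $\Phi\le K_1^3$ on $[t_1,T)$. Suppose that this bound holds on an
interval $[t_1,t_2]$. We check \eqref{S2} there. If $s\le S^{C_2}$, it follows from
\eqref{gap} and \eqref{imp}. If $S^{C_2}\le s\le K/\eta$, then
$\min\{s,K\}\ge\eta s$, and \eqref{hb} gives
\[
a(t,s)\le Cs^n(\eta s)^{-m}Z\lesssim K_1^3S^{-\beta C_2}=K_1^{-1},
\]
so that $a(t,s)\le\eta_1$ again. Thus Lemma \ref{small} applies on $[t_1,t_2]$.

Since $m>2$, \eqref{en} and \eqref{hb} give $\|\pi\|_2^2\lesssim1+Z$. Hence, by
\eqref{low},
\[
SK^{-1}\|\na z\|_2^2\lesssim S\|\sr w\|_2+SK^{-1}(1+\Phi).
\]
Combine this with \eqref{phi} and \eqref{J}, and absorb $\|\sr w\|_2$ by Young's
inequality. The result is
\[
\Phi'\lesssim S^2K^{m-2}(1+\Phi)+\|\na u\|_2^2 .
\]
Now $\int_{t_1}^TK^{m-2}dt=N\beta^{-1}K_1^{-\beta}=CS^{-3}$. Gronwall's inequality
and \eqref{en} therefore give $\Phi\lesssim K_1^2$, and hence $\Phi\le K_1^3/2$, on
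$[t_1,t_2]$. The claim follows by continuity.

As $t\to T$, we have $K(t)\to\infty$, and $\rho(t)\to\rho(T)$ uniformly. By
\eqref{hb} and Fatou's lemma,
$\int\rho^\sharp(T)^{\ga m}\le CK_1^3\le S^{C_2}$. \fin

\section{A priori estimates (II)}

We first derive \eqref{H1}--\eqref{H3} from the assumptions of the theorems.
The restriction on the viscosities enters only through the following lemma.

\begin{lemma}\label{lp}
Assume \eqref{visc}. There is $p_1>p_*$ with the following property. Let
$2<p\le p_1$, let $\omega(\xi)$ be $\xi^{p-2}$ or $\min\{\xi,1\}^{p-2}$, and put
$\Psi(\xi)=\int_0^\xi\omega(\tau)\tau\,d\tau$. Then, on $(0,T^*)$,
\begin{equation}\label{lp1}
\frac d{dt}\int\rho\Psi(|u|)+c\big\|\omega(|u|)^{1/2}u\big\|_6^2
\le C\int\omega(|u|)|P-P_\infty|^2 .
\end{equation}
\end{lemma}

\pf Multiply the momentum equation by $\omega(|u|)u$. The viscous term becomes
$\int\omega(|u|)\mathcal D$, where
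\[
\mathcal D=\mu|\na u|^2+\mu(r-2)\big|\na|u|\big|^2
+(\mu+\lambda)\dv u\,\big(\dv u+(r-2)d_1\big).
\]
Here $d_1=|u|^{-2}u_iu_j\partial_ju_i$, and at each point $r$ equals $2$ or $p$. Let
$d_2=\dv u-d_1$. In an orthonormal frame whose first vector is $u/|u|$, one sees that
$|\na u|^2\ge d_1^2+d_2^2/2$ and $|\na|u||^2\ge d_1^2$. Therefore
\[
\mathcal D-\varepsilon|\na u|^2\ge\big(\nu(r-1)-\varepsilon\big)d_1^2
+(\mu+\lambda)r\,d_1d_2+\frac{3\mu+2\lambda-\varepsilon}2\,d_2^2
\]
for $0<\varepsilon<\mu$. The right-hand side is nonnegative for small
$\varepsilon$, provided that
\[
(\mu+\lambda)^2\frac{r^2}{r-1}<2\nu(3\mu+2\lambda).
\]
For $r=p_*$ this is the second inequality of \eqref{visc}. Since $r^2/(r-1)$
increases for $r\ge2$, we obtain $\mathcal D\ge c|\na u|^2$ for $2\le r\le p_1$,
with some $p_1>p_*$. The pressure term is at most
$C\int\omega(|u|)|P-P_\infty||\na u|$. Young's and Sobolev's inequalities now give
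\eqref{lp1}. \fin

\begin{lemma}\label{vel}
Suppose that $\|\rho-\rho_\infty\|_{q_*,\infty}\le M$ on $[t_0,T]$. Assume either
that $\|u\|_{r_*,\infty}\le M$ on $[t_0,T]$ or that \eqref{visc} holds. Then
\eqref{H1}--\eqref{H3} hold with $M^C$ in place of $M$.
\end{lemma}

\pf The bound \eqref{H1} is immediate. Also, \eqref{H2} for $\xi\le C_0$ follows
from \eqref{en}.

Suppose that $\|u\|_{r_*,\infty}\le M$. For $\xi\ge1$ and $E=\{|u|>\xi\}$,
\eqref{exps} gives
\[
\int_E\rho\lesssim|E|+|E|^{1-1/q_*}\lesssim\xi^{-p_*},
\]
which is \eqref{H2}. The bound \eqref{H3} holds because $\|u\|_{r_*,\infty}$ is
scale invariant and $L^{r_*,\infty}\subset L^3+L^\infty$.

Suppose now that \eqref{visc} holds. Then $2<n<3$, and \eqref{en} and \eqref{H1}
give the scale-invariant bound $\|P-P_\infty\|_{n,\infty}\lesssim1$. Put
\[
\mathcal N(t)=\sup_{\xi>0}\xi^{p_*}\int_{\{|u(t)|>\xi\}}\rho,\qquad
\mathcal N_T=\sup_{t_0\le t\le T}\mathcal N(t).
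\]
Since $u$ is bounded on $[t_0,T]$ and the energy is finite, $\mathcal N_T<\infty$
and $\mathcal N(t_0)\le C_0$.

Fix $s\ge s_0$, pass to $(\rho^s,u^s)$, and drop the superscript. We apply Lemma
\ref{lp} with $p=p_1$ and $\omega=\min\{|u|,1\}^{p-2}$, and write
\[
X=\int\rho\Psi(|u|),\qquad D=\|\omega^{1/2}u\|_6^2 .
\]
For $0<\tau<1$ we have $|\{\omega>\tau\}|\le\tau^{-3p/(p-2)}D^3$. Hence
\[
\int\omega|P-P_\infty|^2\lesssim\int_0^1|\{\omega>\tau\}|^{1-2/n}d\tau
\le CD^{3-6/n}.
\]
The integral in $\tau$ converges because $p>n/(3-n)=(\ga+1)/(\ga-1)$. As
$3-6/n<1$, we conclude that
\begin{equation}\label{XD}
X'+cD\le M^C .
\end{equation}

Next, $\Psi(\xi)$ is comparable to $\min\{\xi^p,\xi^2\}$, and $2<p_*<p$. Thus
\begin{equation}\label{XN}
c\int_{\{|u|>1\}}\rho\le X\le C\mathcal N,\qquad
\int_{\{|u|\le\varepsilon\}}\rho\Psi(|u|)\le C\varepsilon^{p-p_*}\mathcal N
\quad(0<\varepsilon<1).
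\end{equation}
The set $E=\{|u|>\varepsilon\}$ has measure at most $\varepsilon^{-3p}D^3$, and
$\|\rho\one_E\|_{3/2}\lesssim1+|E|^{2/3}$. By H\"older's inequality,
\[
X\le C\varepsilon^{p-p_*}\mathcal N_T+M^C\big(1+\varepsilon^{-2p}D^2\big)D .
\]
By \eqref{XD}, $X'\ge0$ is possible only when $D\lesssim1$. Therefore
\[
X\le X(st_0)+C\varepsilon^{p-p_*}\mathcal N_T+M^C\varepsilon^{-2p}
\qquad\mbox{on }[st_0,sT].
\]
The level $|u^s|=1$ corresponds to $\xi=s^{(\ga-1)/(2\ga)}$ in the original
variables. Taking the supremum over $s\ge s_0$, and using \eqref{XN} and the bound
for $\xi\le C_0$, we get
\[
\mathcal N_T\le C_0+C\varepsilon^{p-p_*}\mathcal N_T+M^C\varepsilon^{-2p}.
\]
A small choice of $\varepsilon=\varepsilon(\ga,\mu,\lambda)$ gives
$\mathcal N_T\lesssim1$, which is \eqref{H2}. Now $X\lesssim1$, so \eqref{XD}
implies $\int_ID\,dt\lesssim1+|I|$. Since
$\|u\|_{L^3+L^\infty}\le C(1+D^{1/2})$, \eqref{H3} follows. \fin

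It remains to show that the conclusion of Proposition \ref{pro} rules out a
singularity.

\begin{lemma}\label{cont}
Suppose that $\rho^\sharp\in L^b(t_0,T^*;L^{\ga m})$ for every $b<\infty$. Assume
either that $u\in L^b(t_0,T^*;L^{r_*,\infty})$ for every $b<\infty$ or that
\eqref{visc} holds. Then the solution extends beyond $T^*$.
\end{lemma}

\pf In this proof all time norms are taken over $(t_0,T^*)$, and $C$ may depend on
the solution but not on $t$. We no longer truncate the pressure, and put
\[
\pi=P-P_\infty,\qquad U=\nu^{-1}\na\Delta^{-1}\pi,\qquad z=u-U,\qquad
Y=\|\sr\dot u\|_2^2 .
\]
Then $Lz=\rho\dot u$.

{\it Step 1: the acceleration.} By assumption and \eqref{en}, $\pi\in L^b_tL^m$ for
all $b<\infty$. By \eqref{exps}, it follows that $U\in L^b_tL^{3p_*}$. If
\eqref{visc} holds, we apply Lemma \ref{lp} with $\omega=|u|^{p_*-2}$. The
right-hand side of \eqref{lp1} is at most $C\|\pi\|_m^2\|u\|_{3p_*}^{p_*-2}$, and so
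$u\in L^{p_*}_tL^{3p_*}$. In the other case we split $u$ at the level $|u|=1$.
Either way, $z$ is a finite sum of fields $z_i$, each of one of two types:
\begin{itemize}
\item[(a)] $z_i\in L^{p_*}_tL^{r_i}$ with $r_i=3p_*$;
\item[(b)] $z_i\in L^b_tL^{r_i}$ for all $b<\infty$, with $r_i$ as close to $r_*$ as
we wish.
\end{itemize}
Define
\[
\vartheta_i=\Big(\frac1{r_i}+\frac1{2\ga m}\Big)\Big/\Big(\frac13-\frac1{2\ga m}\Big).
\]
If $\ga m$ is replaced by the smaller number $q_*$, this expression equals
$1-2/p_*$ for $r_i=3p_*$, and equals $1$ for $r_i=r_*$. Hence $\vartheta_i<1-2/p_*$
in case (a), and we may arrange that $\vartheta_i<1$ in case (b).

Let $1/l_i=1/2-1/r_i$. H\"older's inequality gives
\[
\|\rho^\sharp\dot u\|_{l_i}\le\|\rho^\sharp\|_{\ga m}^{(1+\vartheta_i)/2}\,
Y^{(1-\vartheta_i)/2}\,\|\dot u\|_6^{\vartheta_i}.
\]
The part $(\rho-\rho^\sharp)\dot u$ obeys the analogous bound with a constant
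prefactor and with $3/r_i<\vartheta_i$ in place of $\vartheta_i$. An integration by
parts shows that $\|\na z\|_4^2\le C\||z||\na^2z|\|_2$. Therefore, for any
$\varepsilon>0$,
\begin{equation}\label{z4}
\|\na z\|_4^4\le C\sum_i\|z_i\|_{r_i}^2\|\rho\dot u\|_{l_i}^2
\le\varepsilon\|\na\dot u\|_2^2+C(\varepsilon)\alpha(t)Y,
\end{equation}
where
\[
\alpha=\sum_i\big[(1+\|\rho^\sharp\|_{\ga m})(1+\|z_i\|_{r_i})\big]^{2/(1-\vartheta_i)}
\in L^1_t .
\]

For $r\ge3$ let $Z_r=\int\HH[\pi_+^r]$. By \eqref{ren} and Young's inequality,
\begin{equation}\label{Zr}
Z_r'+\frac1{2\nu}\int\pi_+^{r+1}\le C\int\pi_+^{r-1}|\na z|^2 .
\end{equation}
In particular, $Z_3'+(4\nu)^{-1}\|\pi_+\|_4^4\le C\|\na z\|_4^4$. On the other hand,
Lemma \ref{hoff} and \eqref{en} give
\[
Y'+\mu\|\na\dot u\|_2^2\le C\big(\|\na z\|_4^4+\|\pi_+\|_4^4+\|\na u\|_2^2+1\big).
\]
We add to this a large multiple of the inequality for $Z_3$, and use \eqref{z4} and
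Gronwall's inequality. This yields
\begin{equation}\label{Y}
Y+Z_3\in L^\infty_t,\qquad\na\dot u\in L^2_tL^2 .
\end{equation}

{\it Step 2: the upper bound of the density.} Suppose that
$\rho^\sharp\in L^\infty_tL^r$ for some $r\ge3$. By \eqref{Y} and \eqref{hb}, this
is true for $r=3\ga$. Since $6r/(r+3)\le r$ and $2\le6r/(2r+3)<3$,
\[
\|\na z\|_{2r}\le C\|\rho\dot u\|_{6r/(2r+3)}
\le CY^{1/2}+C\big(1+\|\rho^\sharp\|_{6r/(r+3)}\big)\|\na\dot u\|_2\in L^2_t .
\]
By \eqref{Zr}, \eqref{hb} and \eqref{en}, we have
$Z_r'\le C\|\na z\|_{2r}^2(1+Z_r)$, and so $\rho^\sharp\in L^\infty_tL^{\ga r}$.
After finitely many steps, $\rho^\sharp\in L^\infty_tL^{12}$. Then
\[
\|\na z\|_\infty\le C\big(\|\rho\dot u\|_2+\|\rho\dot u\|_4\big)\in L^2_t .
\]
Since $\dot\rho\le\rho(P_\infty/\nu+|\dv z|)$, the density is bounded on
$[t_0,T^*)$. Consequently $\dv u,\curl u\in L^2_tL^\infty$, and
$\rho-\rho_\infty\in L^\infty_tL^{\tilde p}$. (The last bound follows from
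\eqref{en} if $\rho_\infty>0$, and from the continuity equation if
$\rho_\infty=0$.) The identity $Q(u)=\int\pi\dv u-\int\rho\dot u\cdot u$ shows that
$\na u\in L^\infty_tL^2$.

{\it Step 3: the gradient of the density.} We conclude as in \cite{HLX}. For
$r\in\{2,q\}$,
\[
\frac d{dt}\|\na\rho\|_r\le C\|\na u\|_\infty\|\na\rho\|_r+C\|\na^2u\|_r,\qquad
\|\na^2u\|_r\le C\big(\|\rho\dot u\|_r+\|\na\rho\|_r\big),
\]
and $\|\rho\dot u\|_r\in L^2_t$. By Lemma \ref{bkm}, the function
$f=\log(3+\|\na\rho\|_q)$ satisfies $f'\le\alpha_1f$ with $\alpha_1\in L^1_t$. Hence
$\na\rho\in L^\infty_tL^q$ and $\na u\in L^1_tL^\infty$, and then
$\na\rho\in L^\infty_tL^2$. The norms which determine $T_0$ in Lemma \ref{loc} are
thus bounded up to $T^*$. Restarting the solution at a time close to $T^*$ extends
it beyond $T^*$. \fin

\section{Proofs of Theorems \ref{t1}--\ref{t3}}

\noindent{\it Proof of Theorems \ref{t1} and \ref{t2}.} Let $A(t)$ be the numerator
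in \eqref{main1} or in \eqref{main2}, respectively. We first show that, for $T$ and
$M$ as in Section 3,
\begin{equation}\label{triple}
\sup_{t_0\le t\le T}A(t)\le M\quad\Longrightarrow\quad
\int\rho^\sharp(T)^{\ga m}\le\exp\exp\exp(M^{C_3}),
\end{equation}
where $C_3=C_3(\ga,\mu,\lambda)$.

By Lemma \ref{vel}, after replacing $M$ by a power of itself, we may assume
\eqref{H1}--\eqref{H3}. Put
\[
\varepsilon=\exp(-M^{C_1}),\qquad S_0=\exp(M^{C_1}),\qquad S_{i+1}=S_i^{3C_2}.
\]
The intervals $[S_i^{1/2}/2,S_i^{C_2}]$ are pairwise disjoint. The function
$s^{-n}a(T,s)$ is nonincreasing in $s$. So if \eqref{gap} fails for $S=S_i$, the
integral of $a(T,s)/s$ over the $i$-th interval is at least $c\varepsilon$. On the
other hand,
\begin{equation}\label{cake}
\int_{s_0}^\infty a(T,s)\frac{ds}s\le C\|\rho(T)-\rho_\infty\|_{q_*}^{q_*}.
\end{equation}
Hence \eqref{gap} holds with $S=S_i$ for some $i\lesssim1/\varepsilon$. Proposition
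\ref{pro} then gives \eqref{triple}.

Take $c=1/(2C_3)$, and suppose that the upper limit in the theorem is finite. Then,
for $t_0$ close enough to $T^*$ and some constant $A_0$,
\[
A(t)\le A_0\Big(\log\log\log\frac1{T^*-t}\Big)^c\qquad\mbox{on }[t_0,T^*).
\]
The right-hand side increases to infinity. For $T$ close to $T^*$ we may take its
value at $T$ as $M$ in \eqref{triple}. This shows that
$\|\rho^\sharp(T)\|_{\ga m}=O((T^*-T)^{-\kappa})$ for every $\kappa>0$. The
assumptions of Lemma \ref{cont} are therefore satisfied, and the solution extends
beyond $T^*$. This contradiction proves both theorems. \fin

\noindent{\it Proof of Theorem \ref{t3}.} Take $t_0=T^*/2$. By Lemma \ref{vel}, the
bounds \eqref{H1}--\eqref{H3} hold with $M$ independent of $T<T^*$. Let
\[
a_*(s)=\liminf_{t\to T^*}a(t,s),
\]
and suppose that \eqref{main3} fails, so that $a_*(s)\to0$ as $s\to\infty$. Taking
the lower limit as $t'\to T^*$ in Lemma \ref{back}, we obtain
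\[
a(T,s)\lesssim B^{-1}+\big(2^{nB}a_*(2^{-B}s)\big)^{1/2}
\qquad\mbox{if }s\ge s_0\mbox{ and }s(T^*-T)\le1 .
\]
Choose first $B$ and then $S$ large. Then \eqref{gap} holds, with this fixed $S$,
for every $T<T^*$ such that $S^{C_2}(T^*-T)\le1$. By Proposition \ref{pro},
$\rho^\sharp\in L^\infty(t_0,T^*;L^{\ga m})$. Lemma \ref{cont} extends the solution
beyond $T^*$, which is impossible. This proves \eqref{main3}.

Finally, suppose that $\|\rho(t)-\rho_\infty\|_{q_*}$ stays bounded along a sequence
of times tending to $T^*$. Then \eqref{cake} and Fatou's lemma give
$\int_{s_0}^\infty a_*(s)\,ds/s<\infty$. Since $s^{-n}a_*(s)$ is nonincreasing, this
forces $a_*(s)\to0$, contrary to \eqref{main3}. \fin

\end{document}
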